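\documentclass{article}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theo}{Theorem}
\newtheorem{lemm}{Lemma}
\newtheorem{rema}{Remark}

\newcommand{\cqfd}{\mbox{}\nolinebreak\hfill\rule{2mm}{2mm}\medbreak\par}
\newcommand{\CH}{{\rm CH}}
\newcommand{\Tor}{{\rm Tor}}
\newcommand{\dlog}{d\log}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Qbar}{\overline{\mathbb Q}}

\title{Decompositions of the diagonal and torsion of large order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

Let $X$ be a smooth connected complex projective variety of dimension $d$, and let $x\in X$. A {\it Chow decomposition of the diagonal} is an equality
$$\Delta_X=X\times x+Z\quad\hbox{in }\CH^d(X\times X),$$
where the cycle $Z$ is supported on $D\times X$ for some divisor $D$. A {\it cohomological decomposition} is the same equality in $H^{2d}(X\times X,{\mathbb Z})$. Stably rational varieties have both. How far is the second property from the first?

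The nilpotence conjecture predicts that they are equivalent with rational coefficients. The gap should therefore be measured by the {\it torsion order} $\Tor(X)$, the least positive integer $\tau$ such that $\tau(\Delta_X-X\times x)$ is rationally equivalent to a cycle supported on some $D\times X$ \cite{CL}. Voisin proved that there is no gap for surfaces with $\CH_0={\mathbb Z}$, for cubic fourfolds and for cubics of odd dimension \cite{V2}. She asked whether a gap can occur at all. Ottem recently showed that it can: his example is a resolution of a quartic double solid with ten nodes \cite{O}. Such a threefold has a unirational parametrization of degree $2$, so its torsion order is $2$.

This leaves room for the hope that the gap is an effect of small primes, bounded in terms of the dimension. The same issue arose for non-algebraic torsion classes. Soul\'e and Voisin \cite{SV} showed that the method of Atiyah and Hirzebruch \cite{AH} only reaches primes at most equal to the dimension, and then found such classes for arbitrarily large primes in dimension five.

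We prove that the gap between the two decompositions is unbounded in a fixed dimension. {\it For every integer $n$ prime to $6$, there is a sixfold which has a cohomological decomposition of the diagonal, and whose torsion order is finite and divisible by $n$} (Theorem \ref{thsix}). So the two notions do not become equivalent in dimension six after inverting any finite set of primes. There is also a {\it unirational} variety with the same properties, of dimension depending on $n$ (Theorem \ref{thuni}). All these varieties are explicit and defined over number fields. Our method does not reach the primes $2$ and $3$, nor dimensions below six.

The cohomological decomposition comes from the vanishing of an exterior cube, a device used with rational coefficients by Voisin \cite{V1} and Kimura \cite{Ki}. The torsion order is bounded below by means of a logarithmic form whose residues are $p$-adically much smaller than the form itself (Theorem \ref{thobs}). This obstruction is related to the use of differential forms in characteristic $p$ by Bloch and Esnault \cite{BE}, Koll\'ar \cite{Ko} and Totaro \cite{To}, but it requires no model of the variety. The idea of playing these two facts against each other was suggested by the examples of Bhatt, Morrow and Scholze \cite{BMS}, in which the reduction of a variety has more cohomology than the variety. The passage to unirational varieties adapts constructions of Colliot-Th\'el\`ene and Ojanguren \cite{CTO} and of Schreieder \cite{Sch}.

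\section{On the diagonal of a quotient variety}\label{secquot}

Write $A_0$ for the Chow group of zero-cycles of degree zero. We use the following standard facts (see \cite{CL}, \cite{V2}). An integer is a multiple of $\Tor(X)$ if and only if it kills $A_0(X_F)$ for every field $F\supset{\mathbb C}$. The torsion order is a birational invariant, and it divides the degree of any unirational parametrization. If $X$ is defined over $\Qbar$, then by specialization the decomposition of $\Tor(X)\Delta_X$ can be found over a number field.

Let a finite group $H$ act faithfully on a smooth connected projective variety $V$, and let $X$ be a smooth projective model of $V/H$. The closure $\Gamma$ of the graph of $\pi:V\dashrightarrow X$ and its transpose define maps $\pi_*$ and $\pi^*$ on $\CH_0$, over any extension of the ground field. Zero-cycles can be moved into the open sets where $\pi$ is an $H$-torsor, so
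\begin{equation}\label{pushpull}
\pi^*\pi_*=\sum_{h\in H}h_*,\qquad \pi_*\pi^*=|H|,\qquad \pi_*h_*=\pi_* .
\end{equation}
We denote by $\Gamma_g$ the graph of an automorphism $g$.

\begin{lemm}\label{crit}
Let a finite group $G$ act faithfully on $V$, let $H\subset G$ be a subgroup, and let $X$ be a smooth projective model of $V/H$. Assume that

(a) $V/G$ is rational;

(b) the cycle $\Theta=[G:H]\sum_{h\in H}\Gamma_h-\sum_{g\in G}\Gamma_g$ has zero class in $H^*(V\times V,{\mathbb Z})$;

(c) $\Tor(X)$ is finite and prime to $|G|$.

\noindent Then $X$ has a cohomological decomposition of the diagonal.
\end{lemm}

\noindent{\bf Proof.} By (a) and (\ref{pushpull}) applied to $G$, the operator $\sum_{g\in G}g_*$ kills $A_0(V_F)$ for all $F$. Hence the correspondence $z=\Gamma\circ\Theta\circ{}^t\Gamma$ acts on $A_0(X_F)$ as multiplication by $|G||H|$. By (c), some multiple $mz$ acts on all these groups as the identity.

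The cycle $z_*x$ has degree zero. It vanishes, since $A_0(X)$ is divisible and of finite exponent. If $\delta\in X({\mathbb C}(X))$ is the generic point, we thus have $mz_*\delta=\delta-x$. By the localization sequence, $\Delta_X-X\times x-mz$ is rationally equivalent to a cycle supported on some $D\times X$. Finally, $z$ is homologous to zero by (b).
\cqfd

\section{Logarithmic forms with small residues}\label{secforms}

Fix a prime $p$ and a valuation $v$ of $\Qbar$ with $v(p)=1$. Let $K$ be a number field and $R\subset K$ the valuation ring of $v$. In this section fields are finitely generated over $K$, and $\Omega^q_F$ means $\Omega^q_{F/K}$. By a valuation ring of $F$ we mean one, of any rank, whose intersection with $K$ is $R$.

For such a ring $\cO$, let $\Lambda^q(\cO)\subset\Omega^q_F$ be the $\cO$-submodule generated by the forms
$$\dlog u_1\wedge\ldots\wedge\dlog u_q,\qquad u_i\in F^*.$$
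It contains the image of $\Omega^q_{\cO/R}$, because $du=u\,\dlog u$.

Let $\nu$ be a divisorial valuation of $F/K$, with uniformizer $\varpi$ and residue field $\overline F$. Let $\overline\cO$ be a valuation ring of $\overline F$. Its inverse image $\cO$ is a valuation ring of $F$. Writing each $u_i$ as a power of $\varpi$ times a $\nu$-unit, we see that any element of $\Lambda^q(\cO)$ has the form
\begin{equation}\label{split}
\omega'+\dlog\varpi\wedge\omega'',
\end{equation}
where $\omega'$ and $\omega''$ are regular at $\nu$ and restrict to elements of $\Lambda^q(\overline\cO)$ and $\Lambda^{q-1}(\overline\cO)$. The restriction of $\omega''$ is the residue, denoted by $\partial_\nu$.

Let $\omega$ be a regular $q$-form on a smooth $K$-variety $U$, and let $\epsilon\in R$ be non-zero. We say that $\omega$ is
\begin{itemize}
\item {\it bounded} if $x^*\omega\in\Lambda^q(\cO)$ for every field $F$, every valuation ring $\cO$ of $F$ and every $x\in U(F)$;
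\item {\it unramified modulo $\epsilon$} if it is bounded, and if $\partial_\nu(x^*\omega)\in\epsilon\Lambda^{q-1}(\overline\cO)$ for all $F,\nu,\overline\cO$ as above and every $x\in U(F)$.
\end{itemize}
Both properties are preserved by pull-back, by $R$-linear combinations and by enlarging $K$. By (\ref{split}) they are also preserved by exterior products.

A {\it test field of dimension $q$} is the fraction field $L$ of the local ring $\cO_L$ of a smooth $R$-scheme of relative dimension $q$ at a generic point of its special fibre. The valuation $v$ extends to $L$. It also extends to the line $\Omega^q_L$, by giving valuation zero to a generator of $\Omega^q_{\cO_L/R}$. These valuations are unchanged when $K$ is enlarged and the scheme is base changed. Taking the product of two such schemes gives a test field whose dimension is the sum of the two dimensions, and valuations add under exterior product.

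\begin{theo}\label{thobs}
Let a finite group $H$ act faithfully on a smooth projective geometrically connected $K$-variety $V$, and let $X$ be a smooth projective model of $V_{\mathbb C}/H$, of finite torsion order. Let $\omega$ be an $H$-invariant $q$-form, $q>0$, on a dense $H$-stable open set $U\subset V$. Assume that $\omega$ is unramified modulo $\epsilon$. Then, for every test field $L$ of dimension $q$ and every $x\in U(L)$,
$$v(\Tor(X))\ \geq\ v(\epsilon)-v(x^*\omega)-v(|H|)-1 .$$
\end{theo}

\noindent{\bf Proof.} For a zero-cycle $z=\sum n_y[y]$ on $U_L$, put
$$\langle z,\omega\rangle=\sum n_y\,{\rm Tr}_{L(y)/L}(y^*\omega)\in\Omega^q_L .$$
We claim that
\begin{equation}\label{recip}
v(\langle z,\omega\rangle)\geq v(\epsilon)-1\quad\hbox{if $z=0$ in }\CH_0(V_L).
\end{equation}

By the moving lemma for Bloch's cycle complex of a smooth projective variety (\cite{L}, Part I, Ch.~II, \S3.5), the rational equivalence can be chosen in good position with respect to $V\setminus U$. So we may assume that $z=\gamma_*{\rm div}(\phi)$, where $\gamma:B\to V_L$ is a morphism from a smooth connected projective curve over $L$, and $\gamma^{-1}(U_L)$ is non-empty and contains the zeros and poles of $\phi$.

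As $L$ has transcendence degree $q$, we have $\Omega^{q+1}_{L(B)}=\Omega^1_{L(B)/L}\otimes_L\Omega^q_L$. The residue theorem on $B$ therefore gives
$$\sum_{\nu\in B}{\rm Tr}_{L(\nu)/L}\,\partial_\nu(\dlog\phi\wedge\gamma^*\omega)=0 .$$
The points of $\gamma^{-1}(U_L)$ contribute $\langle z,\omega\rangle$. At any other point $\nu$ the function $\phi$ is a unit, and the residue is
$$r_\nu=-\dlog\phi(\nu)\wedge\partial_\nu(\gamma^*\omega).$$

Let $A$ be the integral closure of $\cO_L$ in $L(\nu)$, and let $\overline\cO$ be its localization at a maximal ideal. By assumption $r_\nu\in\epsilon\Lambda^q(\overline\cO)$. The module $\Lambda^q(\overline\cO)$ is generated by products of logarithmic differentials of units and of at most one uniformizer, and this uniformizer divides $p$. Hence $p\epsilon^{-1}r_\nu$ lies in the image of $\Omega^q_{\overline\cO/R}$. This holds at every maximal ideal, so $p\epsilon^{-1}r_\nu$ lies in the image of $\Omega^q_{A/R}$.

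The algebra $A$ is finite and flat over $\cO_L$, and it is a local complete intersection because both rings are regular. For such an algebra the trace sends $\Omega^q_{A/R}$ to $\Omega^q_{\cO_L/R}$ (\cite{Ku}, \S16). Thus $v({\rm Tr}\,r_\nu)\geq v(\epsilon)-1$, and (\ref{recip}) follows.

Now let $\tau=\Tor(X)$. After enlarging $K$, we may assume that $X$ and the decomposition of $\tau\Delta_X$ are defined over $K$, and that there is a point $x_0\in U(K)$. By (\ref{pushpull}),
$$\tau\sum_{h\in H}(hx-hx_0)=\tau\,\pi^*\pi_*(x-x_0)=0\quad\hbox{in }\CH_0(V_L).$$
The pairing of this cycle with $\omega$ is $\tau|H|\,x^*\omega$. We conclude by (\ref{recip}).
\cqfd

To produce points over test fields we shall use the following fact. Let $p$ be odd, let $N\geq1$, and let $A$ be the henselization of a ring $\cO_L$. Then
\begin{equation}\label{hensel}
\hbox{every element of $1+pNA$ is an $N$-th power in $A$.}
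\end{equation}
Indeed, the polynomial $((1+pw)^N-1)/pN$ has coefficients in ${\mathbb Z}_{(p)}$ and is congruent to $w$ modulo $p$, so Hensel's lemma applies. Note also that ${\rm Frac}(A)$ is a union of test fields of the same dimension as $L$.

\section{An elliptic surface}\label{secsurf}

Let $N>1$ be prime to $6$, and let $\zeta$ be a primitive cube root of unity. Let $E$ be the elliptic curve $\xi_2^2=\xi_1^3+1$, with invariant form $dz=d\xi_1/2\xi_2$ and automorphism $[\zeta](\xi_1,\xi_2)=(\zeta\xi_1,\xi_2)$. The group $P=E[N]$ is a free module of rank one over ${\mathbb Z}[\zeta]/N$.

Let $C$ be the Fermat curve $u_0^N+\zeta u_1^N+\zeta^2u_2^N=0$. Define $t:C\to{\mathbb P}^1$ by
$$(u_0^N:u_1^N:u_2^N)=(1-t:1-\zeta t:1-\zeta^2t).$$
This is a Galois cover with group $\mu_N^3/\mu_N$, branched with index $N$ over the cube roots of unity. The permutation $\sigma_C(u_0:u_1:u_2)=(u_1:u_2:u_0)$ lifts $t\mapsto\zeta t$. Conjugation by $\sigma_C$ makes the Galois group a free module of rank one over ${\mathbb Z}[\zeta]/N$. We identify this module with $P$, and put
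$$S=(E\times C)/P,$$
for the diagonal action, which is free. (Zero-cycles on quotient surfaces of this kind are studied in \cite{V3} and \cite{A}.)

The pair $([\zeta],\sigma_C)$ induces an automorphism $\sigma$ of $S$, of order $3$. We have morphisms $t:S\to{\mathbb P}^1$ and $a:S\to E$, where $a(e,c)=Ne$. The curve $E$ acts on $S$ by translations, and $(a,t):S\to E\times{\mathbb P}^1$ is the quotient by $P\subset E$.

\begin{lemm}\label{top}
The cohomology $H^*(S,{\mathbb Z})$ has no torsion. The eigenspaces of $\sigma$ on $H^*(S,{\mathbb C})$ for $\zeta$ and for $\zeta^2$ have dimension two and lie in odd degrees. The surface $S/\sigma$ is rational.
\end{lemm}

\noindent{\bf Proof.} We have $H^*(S,{\mathbb C})=H^*(E,{\mathbb C})\otimes H^*({\mathbb P}^1,{\mathbb C})$, which gives the second assertion.

Write $E({\mathbb C})={\mathbb C}/M$. The orbifold fundamental group of $C/P$ is
$$\Pi=\langle\gamma_0,\gamma_1\mid\gamma_0^N,\ \gamma_1^N,\ (\gamma_0\gamma_1)^N\rangle,$$
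and $\pi_1(S)$ is the fibre product of $N^{-1}M$ and $\Pi$ over $P$. It is generated by $M$ and by two elements $(m_i,\gamma_i)$, $i=0,1$. Their $N$-th powers are the elements $Nm_i\in M$, which generate $M/NM$. So $H_1(S,{\mathbb F}_\ell)$ is generated by the two elements $(m_i,\gamma_i)$ if $\ell$ divides $N$, and by $M$ otherwise. Since $b_1(S)=2$, the group $H_1(S,{\mathbb Z})$ has no torsion. The first assertion follows from universal coefficients and Poincar\'e duality.

Let $\Sigma\to{\mathbb P}^1$ be the relatively minimal model of the genus one fibration $t^3:S/\sigma\to{\mathbb P}^1$. There are no invariant holomorphic forms of positive degree on $S$, so $q(\Sigma)=p_g(\Sigma)=0$. The fibres of $C$ over $0$ and $\infty$ have $N^2\equiv1$ (mod $3$) points, so each contains a fixed point of $\sigma_C$. Near these points, $\{0\}\times C$ gives $\sigma$-stable local sections of $S\to{\mathbb P}^1$, hence local sections of $\Sigma$. Therefore $\Sigma$ has a single multiple fibre $NF_0$, over $t^3=1$. The canonical bundle formula gives $K_\Sigma=-F_0$, and $\Sigma$ is rational by Castelnuovo's criterion.
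\cqfd

We now fix a prime $p$ dividing $N$, and use the notation of section \ref{secforms}. We take $K$ so large that all of the above, and $\sqrt N$, are defined over $K$. The elements $3$, $\zeta-1$ and $\zeta^2-1$ are units of $R$. Let $S^\circ\subset S$ be the open set where $t^3\neq0,1,\infty$.

Let $\psi:P\to\mu_N$ be the character by which $P$ acts on the function $u_0/u_1$. The $N$-th power of this function is
$$f(t)=\frac{1-t}{1-\zeta t}.$$
The character $\psi\circ[\zeta]$ corresponds in the same way to $u_1/u_2$ and $f(\zeta t)$. Together these two characters identify $P$ with $\mu_N^2$. For $e\in E(F)$, let $k(e)\in F^*/F^{*N}$ be the class of the $\mu_N$-torsor obtained from $[N]^{-1}(e)$ by means of $\psi$. The fibre of $S\to E\times{\mathbb P}^1$ over a point $(e,t)$ with $t^3\neq0,1,\infty$ parametrizes the isomorphisms between the $P$-torsors $[N]^{-1}(e)$ and $C_t$. Hence such an $F$-point lifts to $S^\circ(F)$ if and only if
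\begin{equation}\label{lift}
k(e)=f(t)\quad\hbox{and}\quad k([\zeta]e)=f(\zeta t)\quad\hbox{in }F^*/F^{*N}.
\end{equation}

Let $\cE$ be the smooth model of $E$ over $R$, and let $T=-\xi_1/\xi_2$ be the parameter along its zero section. The Cartier dual of $\cE[N]$ is finite over $R$, so $\psi$ extends to a homomorphism $\cE[N]\to\mu_N$. Pushing out $[N]:\cE\to\cE$, we get a flat $\mu_N$-torsor over $\cE$. Locally for the Zariski topology it has an equation $w^N=u$, where $u$ is a unit, well defined up to $N$-th powers. The torsor is trivial along the zero section, so near this section we can choose
$$u=1+\alpha T+O(T^2),\qquad\alpha\in R.$$
The local forms $\dlog u$ glue modulo $N$ to a global form on $\cE\otimes R/N$, which is a constant multiple of $dz$. Thus on every chart
\begin{equation}\label{ht}
\dlog u\equiv\alpha\,dz\pmod N .
\end{equation}

\begin{lemm}\label{tate}
There is a constant $c_p$, independent of $N$, such that $v(\alpha)\leq c_p$ whenever $v(N)>c_p$.
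\end{lemm}

\noindent{\bf Proof.} The pull-back of the torsor by $[N]$ is trivial. So $u\circ[N]=g^N$ for a function $g$ which restricts to $\psi$ on $\cE[N]$. Differentiating at the origin gives $g'(0)=\alpha$. In other words, $\alpha\,dz$ is the differential of $\psi$, in the cotangent module $(R/N)\,dz$ of $\cE[N]$. The differential of $\psi\circ[\zeta]$ is $\zeta\alpha\,dz$, so the differential of every character of $\cE[N]$ is a multiple of $\alpha\,dz$.

By a theorem of Tate (\cite{Ta}, \S4), the $p$-divisible group of $\cE$ has, over the ring of integers of ${\mathbb C}_p$, a homomorphism to $\mu_{p^\infty}$ with non-zero differential $\alpha_0\,dz$. Restricting it to the $p$-primary part of $\cE[N]$, we see that $c_p=v(\alpha_0)$ has the required property.
\cqfd

From now on we assume that $v(N)>c_p$. Consider the following forms on $S^\circ$:
$$\theta_1=\frac{dt}{1-t^3},\qquad\theta_2=\frac{t\,dt}{1-t^3},\qquad
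\eta=\frac{\alpha}{N\sqrt N}\ a^*dz\wedge\theta_1 .$$
The automorphism $\sigma$ multiplies $a^*dz$ and $\theta_1$ by $\zeta$, and multiplies $\theta_2$ and $\eta$ by $\zeta^2$.

\begin{lemm}\label{small}
The form $\eta$ is unramified modulo $\sqrt N$.
\end{lemm}

\noindent{\bf Proof.} Let $x\in S^\circ(F)$, and let $\cO$ be a valuation ring of $F$. The point $a(x)$ extends to an $\cO$-point of $\cE$, which lies in one of the charts above. By (\ref{lift}) we have $f(t(x))=u(a(x))\,w^N$ for some $w\in F^*$. Taking logarithmic differentials and using (\ref{ht}), we find that
$$\frac1N\,(\alpha\,a^*dz-\dlog f)$$
is bounded. Now $\dlog f=(\zeta-1)\theta_1+(\zeta^2-1)\theta_2$. The bounded forms make up a $\sigma$-stable $R$-module, so we may project to the eigenspaces of $\sigma$. It follows that
$$\beta=\frac1N\,\bigl(\alpha\,a^*dz-(\zeta-1)\theta_1\bigr)\qquad\hbox{and}\qquad\frac{\theta_2}{N}$$
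are bounded.

Next, we have
$$\frac{\theta_1}{\sqrt N}=\frac{t}{\sqrt N}\cdot\frac{\dlog t}{1-t^3}=\frac{\sqrt N}{t}\cdot\frac{\theta_2}{N}.$$
If $t(x)\in\sqrt N\,\cO$, then $1-t(x)^3$ is a unit, and the middle expression pulls back to an element of $\Lambda^1(\cO)$. Otherwise $\sqrt N/t(x)\in\cO$, and the last one does. So $\theta_1/\sqrt N$ is bounded, and so is $\eta=\beta\wedge\theta_1/\sqrt N$.

Finally, let $\nu$, $\overline\cO$ and $\cO$ be as in (\ref{split}). The form $\eta$ is regular on $S$ outside the fibres $t^3=1$. So $\partial_\nu(x^*\eta)=0$ unless the residue of $t(x)$ at $\nu$ is a cube root of unity. In that case $t(x)$ is a unit of $\cO$, so $x^*\theta_1=x^*(\theta_2/t)\in N\Lambda^1(\cO)$. Then $x^*\eta\in\sqrt N\Lambda^2(\cO)$, and its residue lies in $\sqrt N\Lambda^1(\overline\cO)$.
\cqfd

On the other hand, the form $\eta$ itself does not become small as $v(N)$ grows.

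\begin{lemm}\label{large}
There are a test field $L$ of dimension $2$ and a point $x\in S^\circ(L)$ such that $v(x^*\eta)\leq1+2c_p$.
\end{lemm}

\noindent{\bf Proof.} Let $A$ be the henselized local ring of $\cE\times{\mathbb A}^1_R$ at the generic point of the special fibre. Let $e_0\in\cE(A)$ and $y\in A$ be given by the two projections, and put $\rho=p\sqrt N$. As $T$ is \'etale along the zero section, there is a point $e\in\cE(A)$ which reduces to the origin and satisfies $T(e)=\rho y$. Put
$$t=\frac{\alpha\rho y}{\zeta-1}.$$
We have $f(t)=1+(\zeta-1)t+O(t^2)$ and $T\circ[\zeta]=\zeta T$. Hence
$$u(e)\equiv f(t),\qquad u([\zeta]e)\equiv f(\zeta t)\pmod{\rho^2}.$$
Since $\rho^2=p^2N$, it follows from (\ref{hensel}) and (\ref{lift}) that $(e,t)$ lifts to a point of $S^\circ$ over ${\rm Frac}(A)$. Let $x$ be its translate by $e_0$. It is defined over a test field $L\subset{\rm Frac}(A)$.

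We have $a(x)=Ne_0+e$. The point $e$ is algebraic over $K(y)$, so $e^*dz\wedge dy=0$. Therefore
$$x^*\eta=\frac{p\,\alpha^2}{(\zeta-1)(1-t^3)}\ e_0^*dz\wedge dy,$$
which has valuation $1+2v(\alpha)$. We conclude by Lemma \ref{tate}.
\cqfd

\section{Application to sixfolds}\label{secsix}

The group $G=({\mathbb Z}/3)^3\rtimes{\mathfrak S}_3$, of order $162$, acts on $S^3$ by powers of $\sigma$ on each factor and by permutations. Let $\chi:G\to{\mathbb Z}/3$ be the homomorphism which is the sum on $({\mathbb Z}/3)^3$ and is trivial on ${\mathfrak S}_3$. Let $H$ be its kernel, and let $X_N$ be a smooth projective model of $S^3/H$.

\begin{theo}\label{thsix}
For every $N>1$ prime to $6$, the sixfold $X_N$ has a cohomological decomposition of the diagonal. Its torsion order divides $N^6$, and for every prime $p$ dividing $N$,
\begin{equation}\label{bound}
v_p(\Tor(X_N))\ \geq\ \tfrac12\,v_p(N)-4-6c_p .
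\end{equation}
In particular, if $n>1$ is prime to $6$ and $N$ is a large power of $n$, then $\Tor(X_N)$ is divisible by $n$.
\end{theo}

\noindent{\bf Proof.} We begin with (\ref{bound}), which is empty unless $v(N)>c_p$. The form
$$\Omega=pr_1^*\eta\wedge pr_2^*\eta\wedge pr_3^*\eta$$
on $(S^\circ)^3$ is invariant under permutations, because $\eta$ has {\it even} degree. So $g^*\Omega=\zeta^{2\chi(g)}\Omega$ for $g\in G$, and $\Omega$ is $H$-invariant. By Lemma \ref{small} it is unramified modulo $\sqrt N$. By Lemma \ref{large} it has valuation at most $3+6c_p$ at some point over a test field of dimension $6$. Theorem \ref{thobs} now gives (\ref{bound}).

Next we show that $\Tor(X_N)$ divides $N^6$. The map $(a,t)$ induces a rational map $\Phi$, of degree $N^6$, from $X_N$ to a smooth projective model $X'$ of $(E\times{\mathbb P}^1)^3/H$. The function field of $E^3/H$ is generated by the elementary symmetric functions of the three coordinates $\xi_2$ and by the product $w$ of the three coordinates $\xi_1$. The only relation is $w^3=\ell_+\ell_-$, where $\ell_\pm=\prod(\xi_2\pm1)$ are independent affine linear forms in the symmetric functions. So $E^3/H$ is rational. Since $H$ acts faithfully on $E^3$ and linearly on $(t_1,t_2,t_3)$, the variety $X'$ is birational to a vector bundle over an open subset of $E^3/H$. Thus $X'$ is rational too.

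On $E$, the divisors $D_0=N^2[0]$ and $D_\infty=\sum_{e\in P}[e]$ are linearly equivalent. A function with divisor $D_\infty-D_0$ is an eigenvector of $[\zeta]$, and its order $1-N^2$ at the origin is divisible by $3$, so it is invariant. Hence every member $D_\mu$ of the pencil is stable under $[\zeta]$. The subschemes $D_\mu^3$ form an $H$-stable curve ${\mathcal D}\subset E^3\times{\mathbb P}^1$, finite and flat over ${\mathbb P}^1$.

Let $U\subset(S^\circ)^3$ be the open set where the $t_i^3$ are distinct. It is stable under $E^3$, and $H$ acts freely on it. We may assume that $X_N$ contains $U/H$. Projection and translation give two morphisms
$${\mathbb P}^1\times U/H\ \longleftarrow\ ({\mathcal D}\times U)/H\ \longrightarrow\ U/H,$$
the first of which is finite and flat. Over the generic point $\delta$ of $X_N$, the fibres at $\mu=0$ and $\mu=\infty$ map to the cycles $N^6\delta$ and $\Phi^*\Phi_*\delta$. These cycles are therefore rationally equivalent. As $X'$ is rational, the class of $\Phi^*\Phi_*\delta$ comes from a zero-cycle defined over ${\mathbb C}$. It follows that $N^6$ kills $A_0((X_N)_F)$ for all $F$, as required.

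It remains to check the hypotheses of Lemma \ref{crit}. We have just proved (c). The quotient $S^3/G$ is the symmetric cube of the rational surface $S/\sigma$, and is rational by \cite{M}. This gives (a). For (b), the cycle
$$\Theta=3\sum_{h\in H}\Gamma_h-\sum_{g\in G}\Gamma_g$$
acts on $H^*(S^3,{\mathbb C})$ as $162$ times the projector onto the eigenspaces of the two characters $\zeta^{\chi}$ and $\zeta^{2\chi}$. Each of these eigenspaces consists of the ${\mathfrak S}_3$-invariants in $Q^{\otimes3}$, where $Q\subset H^*(S,{\mathbb C})$ is one of the two eigenspaces of Lemma \ref{top}. Since $Q$ lies in {\it odd} degrees, this space of invariants is $\bigwedge^3Q$, which vanishes because $\dim Q=2$. So $\Theta$ has zero class in complex cohomology. The cohomology of $S^6$ has no torsion, hence (b) holds.
\cqfd

\begin{rema}{\rm
The variety $S^3$ is dominated by a product of curves, and $\Theta\circ\Theta=162\,\Theta$. So $\Theta$ is a torsion cycle, by Kimura's nilpotence theorem \cite{Ki}. By the proof of Lemma \ref{crit}, its order is a multiple of $\Tor(X_N)$. The prime-to-$6$ component of $\Theta$, divided by $162$, is thus a homologically trivial idempotent in $\CH^6(S^3\times S^3)$, of order divisible by $n$ when $N$ is a large power of $n$. Being equal to all of its powers, it lies in every step of the filtration of Hiroshi Saito. This gives torsion cycles of the kind asked for at the end of \cite{SV}, \S4.}
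\end{rema}

\section{Application to unirational varieties}\label{secuni}

We keep the integer $N$. Take variables $r,s,w_0,\ldots,w_{N-1}$, and let ${\mathcal N}$ be the norm of $\sum w_i\,r^{i/N}$ for the extension ${\mathbb Q}(r^{1/N})/{\mathbb Q}(r)$. Put
$$\lambda=\frac{\zeta r+N^2(1+r^2)}{r+N^2(1+r^2)},\qquad
b_j=\frac{\zeta^js-1}{\zeta^js-\lambda}\quad(j\in{\mathbb Z}/3).$$
The function $\lambda$ of $r$ is not constant, and takes the value $1$ at $0$ and at $\infty$. Over the open subset of the $(r,s)$-plane where $\lambda$ is defined and $r(s^3-1)(s^3-\lambda^3)\neq0$, the equation
\begin{equation}\label{norm}
{\mathcal N}=b_0b_1b_2=\frac{s^3-1}{s^3-\lambda^3}
\end{equation}
defines a torsor $W^\circ$ under a torus. It has dimension $N+1$, and carries the automorphism $\sigma_W:s\mapsto\zeta s$. Let $W$ be an equivariant smooth projective compactification. Equation (\ref{norm}) can be solved for $s^3$, so $W/\sigma_W$ is rational.

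The form
$$\kappa=\sum_{j\in{\mathbb Z}/3}\zeta^{-j}\kappa_j,\qquad\kappa_j=\dlog r\wedge\dlog b_j,$$
on $W^\circ$ satisfies $\sigma_W^*\kappa=\zeta\kappa$. As before, fix a prime $p$ dividing $N$.

\begin{lemm}\label{brauer}
The form $\kappa$ is unramified modulo $N$. It has valuation zero at some point of $W^\circ$ over a test field of dimension $2$.
\end{lemm}

\noindent{\bf Proof.} The $\kappa_j$ are clearly bounded. Fix a point of $W^\circ(F)$ and a divisorial valuation $\nu$ of $F$, and denote residues at $\nu$ by a bar. By (\ref{norm}), the cyclic algebra $(r,b_0b_1b_2)$ of degree $N$ splits over $F$, so the tame symbol of $r$ and $b_0b_1b_2$ at $\nu$ is an $N$-th power. Hence $\sum_j\partial_\nu\kappa_j\in N\,\dlog\overline F^*$. It is therefore enough to show that two of the three residues $\partial_\nu\kappa_j$ vanish.

If $\nu(r)\neq0$, then $\overline\lambda=1$. So $b_j$ is a unit with residue $1$, unless $\overline s=\zeta^{-j}$, which happens for at most one $j$. If $\nu(r)=0$, then $\partial_\nu\kappa_j=-\nu(b_j)\,\dlog\overline r$. This vanishes when $\overline r$ is algebraic over $K$. When $\overline r$ is transcendental, so is $\overline\lambda$. The six elements $\zeta^{-j}$, $\zeta^{-j}\overline\lambda$ are then distinct, and $\nu(b_j)\neq0$ for at most one $j$. This proves the first assertion.

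Let $A$ be the henselized local ring of ${\rm Spec}\,R[r,s]$ at the generic point of the special fibre. In $A$ we have $\lambda\equiv\zeta$ and $b_0b_1b_2\equiv1$ modulo $N^2$. By (\ref{hensel}), equation (\ref{norm}) has a solution in $A$ with $w_1=\ldots=w_{N-1}=0$. At this point $\kappa$ is integral, and reduces to
$$\dlog r\wedge\sum_j\zeta^{-j}\,\dlog\frac{\zeta^js-1}{\zeta^js-\zeta}.$$
The sum has residue $1-\zeta^{-1}\neq0$ at $s=1$, so the reduction is non-zero.
\cqfd

Let $g\in G$ act on $W$ by $\sigma_W^{\chi(g)}$, and let $Y_N$ be a smooth projective model of $(S^3\times W)/G$. Its dimension is $N+7$.

\begin{theo}\label{thuni}
For every $N>1$ prime to $6$, the variety $Y_N$ is unirational and has a cohomological decomposition of the diagonal. Its torsion order divides $N$ and satisfies the lower bound (\ref{bound}). In particular, if $n>1$ is prime to $6$ and $N$ is a large power of $n$, then $\Tor(Y_N)$ is divisible by $n$, and so is the degree of every unirational parametrization of $Y_N$.
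\end{theo}

\noindent{\bf Proof.} Let $k_0$ be the function field of the rational variety $S^3/G$. The function field of $S^3/H$ is $k_0(t_1t_2t_3)$, and $c=(t_1t_2t_3)^3$ belongs to $k_0$. Put $s'=s/(t_1t_2t_3)$. The function field of $Y_N$ is generated over $k_0$ by $r$, $s'$ and the $w_i$, subject to the relation
$${\mathcal N}=\frac{c\,s'^3-1}{c\,s'^3-\lambda^3}.$$
After adjoining $r^{1/N}$, the norm ${\mathcal N}$ becomes a product of $N$ independent linear forms in the $w_i$, and the relation can be solved for one of them. So $Y_N$ has a unirational parametrization of degree $N$, and $\Tor(Y_N)$ divides $N$.

We apply Lemma \ref{crit} to the group $G\times{\mathbb Z}/3$ acting on $S^3\times W$, and to its subgroup given by the graph of $\chi$. We have just checked (c). The full quotient is the product of the rational varieties $S^3/G$ and $W/\sigma_W$, which gives (a). Choose $g_1\in G$ with $\chi(g_1)=1$. The cycle occurring in (b) is
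$$\sum_{j=0}^{2}\ (\Gamma_{g_1^j}\circ\Theta)\times\Gamma_{\sigma_W^j},$$
where $\Theta$ is the cycle of section \ref{secsix}. It is homologous to zero because $\Theta$ is. Hence $Y_N$ has a cohomological decomposition of the diagonal.

For the lower bound we may again assume that $v(N)>c_p$. The $8$-form $\Omega\wedge\kappa$ on $(S^\circ)^3\times W^\circ$ is $G$-invariant, since $g$ multiplies its two factors by $\zeta^{2\chi(g)}$ and $\zeta^{\chi(g)}$. By Lemmas \ref{small}, \ref{large} and \ref{brauer}, it is unramified modulo $\sqrt N$, and has valuation at most $3+6c_p$ at some point over a test field of dimension $8$. Theorem \ref{thobs} completes the proof.
\cqfd

We do not know whether the torsion order of a threefold with a cohomological decomposition of the diagonal can be arbitrarily large.

\end{document}
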